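# Finite-time pinch-off in the Hele-Shaw and Muskat problems with surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that surface tension alone can pinch off a smooth drop in a Hele-Shaw cell in finite time. The result concerns the full free boundary problem. It holds for the one-phase problem and for the two-phase Muskat problem with any viscosity ratio. The same proof shows that two drops can collide, and that a periodic graph can reach an impermeable bottom, in finite time. The curvature stays bounded up to the singular time. We also obtain finite-time rupture of positive periodic solutions of the lubrication model $h_t+(hh_{xxx})_x=0$.

## 1. Introduction

Two fluids occupy planar regions $\Omega_1(t)$ and $\Omega_2(t)$, separated by an interface $\Gamma(t)$. Let $\mathbf n$ be the unit normal pointing into $\Omega_2$, let $\kappa=\operatorname{div}\mathbf n$ be the curvature, and let $V$ be the normal velocity. The Muskat, or two-phase Hele-Shaw, problem with surface tension is

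$$
\begin{aligned}
&\mu_i u_i=-\nabla p_i,\qquad \operatorname{div}u_i=0 &&\text{in }\Omega_i(t),\\
&V=u_1\cdot \mathbf n=u_2\cdot \mathbf n,\qquad p_1-p_2=\kappa+Gy &&\text{on }\Gamma(t),
\end{aligned}\tag{1.1}
$$

with no flux through the walls of the container. Here $p_i$ includes the gravitational potential, and $G\in\mathbb R$ is gravity times the density difference. We assume $\mu_1>0$ and $\mu_2\ge0$. The case $\mu_2=0$ is the one-phase problem, in which $p_2=0$ and $u_2$ is omitted.

### Previous results

Problem (1.1) is parabolic and locally well posed for arbitrary smooth data. See Escher and Simonett [ES] for one phase, Prüss and Simonett [PS] for two phases, and Nguyen [N] for graphs. Escher, Matioc and Walker [EMW] prove this for periodic layers with two interfaces. These theorems leave open how a solution can end. In particular, can a neck of viscous fluid close in finite time?

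This question has been studied since the early 1990s [C+, DGKZ, GPS], mostly through the lubrication model

$$h_t+(hh_{xxx})_x=0 \tag{1.2}$$

for a neck $|y|<h(x,t)$. There is extensive numerical and formal evidence of finite-time pinch-off for (1.2) [BBDK, ABB, KB, D+]. Almgren [A] gave numerical evidence for a dumbbell-shaped drop in the full problem. The closest rigorous results are the following.

- Constantin, Elgindi, Nguyen and Vicol [CENV] proved that solutions of (1.2) driven by a large boundary pressure pinch off in finite *or infinite* time. They note that finite-time pinch-off had not been proved.
- For $h_t+(h^nh_{xxx})_x=0$, finite-time rupture was proved for $0<n<1/2$ in [BBD], and recently for $0<n<1$ in [R]. This excludes the Hele-Shaw exponent $n=1$.
- Without surface tension, the one-phase problem has splash singularities [CCFG]. There the region that closes contains no fluid. For two fluids of equal viscosity without surface tension, Gancedo and Strain [GS] exclude contact as long as the interfaces stay regular.

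To my knowledge, the finite-time closing of a viscous neck has not been proved for (1.1), or for the unforced equation (1.2).

### Results

We treat three geometries.

- **(A) One drop.** The container is a disc centred at the origin, $G=0$, and fluid 1 forms a drop. If $\mu_2=0$, the container plays no role.
- **(B) Two drops.** The container is the same, $G=0$, $\mu_2>0$, and fluid 2 forms two drops.
- **(C) A layer.** The container is $(\mathbb R/2\pi\mathbb Z)\times(0,y_0)$, $G$ is arbitrary, and fluid 1 lies below a graph.

In (A) and (B), interfaces are symmetric in both axes, and $Q$ denotes the part of the container in the open first quadrant. In (C), interfaces are even in $x$, and $Q=(0,\pi)\times(0,y_0)$.

A **contact profile** is a smooth embedded arc $\gamma_*:[0,\ell]\to\overline Q$, with interior in $Q$, that has two properties. First, near $s=0$,

$$\gamma_*(s)=(s,h_*(s)),\qquad h_*\text{ smooth and even},\qquad h_*(0)=0<h_*''(0).$$

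Second, the arc ends perpendicularly at an interior point of a straight side of $Q$, and continues smoothly by reflection in that side. The side is $\{y=0\}$ in (A), $\{x=0\}$ in (B), and $\{x=\pi\}$ in (C). In (C) the whole arc is the graph of $h_*$, and $\ell=\pi$.

After reflection, examples are the pinched dumbbell $y^2=x^4(1-x^2)$, two equal tangent circles, and the graph $y=1-\cos x$.

**Theorem 1.** *In any of the cases (A), (B), (C), let $\gamma_*$ be a contact profile and let $\delta>0$. There is a $C^\infty$ embedded initial interface, disjoint from the walls, whose smooth solution of (1.1) has maximal existence time $T_*<\delta$ and the following properties.*

1. *The arc $\Gamma(t)\cap\overline Q$ has a parametrization that stays within $\delta$ of $\gamma_*$ in $C^2$, stays bounded in $C^{2,2/5}$, and converges in $C^2$ as $t\uparrow T_*$.*
2. *This arc starts at a point $(0,\tau(t))$, where*
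$$0<\tau(t)\le C(T_*-t)^{5/4}\qquad(0\le t<T_*).$$

*Thus at time $T_*$ the drop pinches off (A), the two drops collide (B), or the interface reaches the bottom (C).*

Since $\|\nabla u_1\|_{L^\infty}\ge|\tau'|/\tau$, these solutions satisfy $\int_0^{T_*}\|\nabla u_1\|_{L^\infty}\,dt=\infty$.

**Theorem 2.** *Let $h_*$ be smooth, even, $2\pi$-periodic and positive on $(0,\pi]$, with $h_*(0)=0<h_*''(0)$. For every $\delta>0$ there is a smooth, positive, periodic solution of (1.2) on an interval $[0,T_*)$, with $T_*<\delta$, such that*
$$\|h(t)-h_*\|_{C^2}<\delta,\qquad h(0,t)\le C(T_*-t)^{5/4}.$$

The singular solutions are found at a threshold within a connected family of data. We do not claim that they are stable, or that the exponent $5/4$ is sharp.

### Idea of the proof

Near the neck, the interface has height comparable to $\tau+x^2$. Closing the neck at speed $|\tau'|$ changes its curvature by about $|\tau'|\log(1/\tau)$. So a neck that keeps its parabolic shape must close with vanishing speed.

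We show that the condition $|\tau'|\le K\tau^{1/5}$ gives estimates that are uniform as $\tau\to0$. These include an approximate $C^{1/4}$ bound on $\tau'$ whose constant is independent of $K$. For a function that *stays positive*, such a bound improves the assumed condition, in the manner of Glaeser's inequality [Gl].

The improvement uses positivity at later times. We therefore run the continuity argument in the initial data rather than in time. We construct a connected family of data, some of which satisfy the condition up to a fixed time and some of which do not. At the boundary between the two classes, the only possibility is that $\tau$ reaches zero.

Locally parabolic touchdown profiles appear in [BBDK, R]. Energy estimates for the flux in (1.2) appear in [CENV]. The last step is a shooting argument in the spirit of Ważewski's principle.

## 2. Formulation

### Standard tools

We use the local theory in the following form.

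**(LT)** *Every smooth embedded interface disjoint from the walls generates a unique maximal solution, smooth on $[0,T_*)$. If initial interfaces converge to it in $C^\infty$ and $t_1<T_*$, their solutions eventually exist on $[0,t_1]$ and converge there in $C^\infty$. If $T_*<\infty$, then $\Gamma(t)$ does not converge in $C^3$, as $t\uparrow T_*$, to an embedded interface disjoint from the walls.*

This is the quasilinear parabolic theory of [ES] and [PS, Theorem 4.1], which allows data less regular than $C^3$. It applies equally in (C), since gravity and the walls contribute only lower-order terms; compare [EMW, N]. For smooth data, higher regularity and continuous dependence up to $t=0$ follow by the usual parameter trick [An]: differentiate the solution with respect to shifts of the curve parameter. By uniqueness, symmetries are preserved.

We also use standard local elliptic estimates, and the following theorem of Leray–Schauder and Browder [Br].

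**(FP)** *Let $X$ be a nonempty closed convex subset of a Banach space. Let $f:[\sigma_0,\sigma_1]\times X\to X$ be continuous with relatively compact range. Then $\{(\sigma,x):f(\sigma,x)=x\}$ contains a compact connected set that projects onto $[\sigma_0,\sigma_1]$.*

### Coordinates

Choose tubular coordinates $Z:[0,\ell]\times(-r_0,r_0)\to\mathbb R^2$, compatible with reflection at both ends, such that

$$Z(s,0)=\gamma_*(s),\qquad \det DZ=1,\qquad Z(s,r)=(s,h_*(s)+r)\quad(s\le4s_0).$$

To obtain them, use a transversal field that is vertical near $s=0$, and reparametrize the transversal variable by area. In (C), use the last formula for all $s$.

A function on $[0,\ell]$ is called *even* or *odd* if it is the restriction of such a function on $\mathbb R/2\ell\mathbb Z$. Regularity always refers to this extension. We call $\eta$ **admissible** if it is even and

$$\|\eta\|_{C^2}\le\delta_0,\qquad \tau:=\eta(0)>0.$$

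The arc $\gamma_\eta(s)=Z(s,\eta(s))$ divides $Q$ into two parts. We denote them by $\Omega_1,\Omega_2$, with $\Omega_1$ below the arc near the origin. Put

$$h=h_*+\eta\quad\text{on }[0,4s_0],\qquad \rho(s)=(\tau+s^2)^{1/2}\quad\text{on }[0,\ell],\qquad k=h_*''(0).$$

We fix $s_0$, and then $\delta_0$, so small that $\gamma_\eta$ meets $[0,4s_0]^2$ only in the graph of $h$, and

$$k/2\le h''\le2k,\qquad h\le \min\{s_0,\ (s+\sqrt\tau)/2\}\qquad\text{on }[0,4s_0]. \tag{2.1}$$

In particular $h\asymp\rho^2$ there. Unless indicated otherwise, constants $c,C$ depend only on $\gamma_*$, the container, the physical parameters and fixed auxiliary functions. **They never depend on $\tau$.** We fix a smooth even cutoff $0\le\chi\le1$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$.

### The equation for the flux

The energy is $L(\eta)=\int_0^\ell F(s,\eta,\eta_s)\,ds$, where $F=|Z_s+\eta_sZ_r|$, with $\frac G2(h_*+\eta)^2$ added in (C). Since $Z$ preserves area, the first variation of $L$ is the pressure jump $\kappa+Gy$. It has the form

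$$q(\eta)=-m(\eta)\eta_{ss}+R(\eta),\qquad m(\eta)=|Z_s+\eta_sZ_r|^{-3}. \tag{2.2}$$

Both $m$ and $R$ are smooth functions of $(s,\eta,\eta_s)$. For admissible $\eta$ they are even and bounded in $C^1$, and $m\asymp1$.

For odd $\varphi$, let $\hat\varphi$ be the function that is harmonic in $\Omega_1$ and $\Omega_2$, equals $\varphi(s)$ at $\gamma_\eta(s)$, and vanishes on $\partial Q$. With $\mu=\mu_i$ in $\Omega_i$, define

$$a_\eta(\varphi,\zeta)=\int_Q\mu\nabla\hat\varphi\cdot\nabla\hat\zeta=\int_0^\ell\zeta\,\mathcal A_\eta\varphi\,ds,\qquad \|\varphi\|_a^2=a_\eta(\varphi,\varphi),$$

where

$$\mathcal A_\eta\varphi=|\gamma_\eta'|\big(\mu_1\partial_{\mathbf n}\hat\varphi|_{\Omega_1}-\mu_2\partial_{\mathbf n}\hat\varphi|_{\Omega_2}\big).$$

A symmetric solution has no flux through $\partial Q$. Hence $u=(-\psi_y,\psi_x)$ for a continuous stream function $\psi$ that vanishes on $\partial Q$ and is harmonic in each fluid. Its trace $\Psi=\psi\circ\gamma_\eta$ is odd. The kinematic condition gives $\eta_t=\Psi_s$, and Darcy's law gives $\partial_s(p_i\circ\gamma_\eta)=\mu_i|\gamma_\eta'|\partial_{\mathbf n}\psi|_{\Omega_i}$. Therefore

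$$v:=\eta_t=\Psi_s,\qquad \mathcal A_\eta\Psi=q(\eta)_s. \tag{2.3}$$

The second equation determines $\Psi$, because $a_\eta$ is positive definite. Note that $v(0,t)=\tau'(t)$ and $v_s(0,t)=0$.

## 3. Elliptic estimates uniform in the neck width

Fix $c_0>0$ so small that the strip

$$S=\{Z(s,r):0<s<\ell,\ |r-\eta(s)|<c_0\rho(s)^2\}$$

lies in $Q$ for all admissible $\eta$, even after doubling its width. Let $\chi_S=\chi\big((r-\eta(s))/(c_0\rho(s)^2)\big)$. Then $|\nabla\chi_S|\le C\rho^{-2}$.

**Lemma 3.** *Let $\eta$ be admissible and $\varphi$ odd. Then*

$$c\|\varphi/\rho\|_{L^2}\le\|\varphi\|_a\le C\|\varphi_s\|_{L^2}. \tag{3.1}$$

*For $0<\alpha<1$, at points $Z(s,r)\in S$ on either side of the interface,*

$$|\nabla\hat\varphi|+|\mathcal A_\eta\varphi(s)|\le C_\alpha\Big(\frac{|\varphi_s(0)|}{\rho(s)}+\frac{\|\varphi_s\|_{C^\alpha}}{\rho(s)^{1-\alpha}}\Big). \tag{3.2}$$

*Proof.* For $s\le s_0$ we have $\varphi(s)^2\le h(s)\int_0^{h(s)}\hat\varphi_y(s,y)^2\,dy$. For $s\ge s_0$, use the trace and Poincaré inequalities in $\Omega_1\setminus\{x\le s_0/2,\ y\le h(x)\}$. This domain is uniformly Lipschitz, and $\hat\varphi$ vanishes on a fixed segment of its boundary. This proves the lower bound in (3.1).

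For the upper bound, apply Dirichlet's principle with the competitor $\varphi(s)\chi_S$, and then Hardy's inequality:

$$\|\varphi\|_a^2\le C\int_0^\ell(\rho^2\varphi_s^2+\rho^{-2}\varphi^2)\,ds\le C\|\varphi_s\|_{L^2}^2.$$

To prove (3.2), put $A=|\varphi_s(0)|$ and $N=\|\varphi_s\|_{C^\alpha}$. The maximum principle gives $|\hat\varphi|\le CN$. Reflect oddly across the straight sides of $Q$. The interior and boundary $C^{1,\alpha}$ estimates [GT, §8.11] give $|\nabla\hat\varphi|\le C_\alpha N$ on $S\cap\Omega_2$ and on $S\cap\Omega_1\cap\{s\ge s_0\}$, where the geometry does not degenerate.

In the neck $\{0<x<2s_0,\ 0<y<h(x)\}$, the argument of $x+\sqrt\tau+iy$ lies in $[0,\pi/6]$ by (2.1). So the harmonic function $\operatorname{Re}(x+\sqrt\tau+iy)^{1+\alpha}$ is comparable to $\rho(x)^{1+\alpha}$. Since $|\varphi(x)|\le Ax+Nx^{1+\alpha}$, the maximum principle gives

$$|\hat\varphi|\le Ax+CN\operatorname{Re}(x+\sqrt\tau+iy)^{1+\alpha}\le C(A\rho+N\rho^{1+\alpha}).$$

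For $x_0\in[0,s_0]$, rescale the reflected region $\{|x-x_0|<h(x_0),\ |y|<h(x)\}$ by $h(x_0)\asymp\rho(x_0)^2$. Its upper and lower boundaries become uniformly $C^2$ graphs at distance comparable to one. The same local estimates now give

$$|\nabla\hat\varphi(x_0,y)|\le C_\alpha\big(\rho^{-2}(A\rho+N\rho^{1+\alpha})+N\big),\qquad\rho=\rho(x_0).$$

This proves (3.2). ∎

For a time-dependent $\eta$, let $\dot a$ denote the time derivative of $a_{\eta(t)}$ with its arguments held fixed.

**Lemma 4.** *For a smooth admissible solution of (2.3) and every odd $\varphi$,*

$$|\dot a(\Psi,\varphi)|\le CW\|\varphi\|_a,\qquad\text{where}\quad W^2:=\frac{|\tau'|^4}{\tau^{3/2}}+\|v\|_{W^{1,8}}^4. \tag{3.3}$$

*Proof.* Fix $t_0$ and form $S$ and $\chi_S$ at that time. For $t$ near $t_0$, the map

$$Z(s,r)\mapsto Z\big(s,\ r+(\eta(s,t)-\eta(s,t_0))\chi_S\big),$$

extended by the identity, is a diffeomorphism of $Q$ taking $\gamma_{\eta(t_0)}(s)$ to $\gamma_{\eta(t)}(s)$. Its velocity at $t_0$ is $X=v\chi_SZ_r$. Pull back the Dirichlet integral and differentiate its minimum. After polarization, this gives

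$$\dot a(\Psi,\varphi)=\int_S\mu\big((\operatorname{div}X)I-DX-DX^{T}\big)\nabla\hat\Psi\cdot\nabla\hat\varphi.$$

Here $|DX|\le C(|v_s|+|v|\rho^{-2})$.

Put $P=|\tau'|\rho^{-1}+\|v\|_{W^{1,8}}\rho^{-1/8}$. Since $W^{1,8}\subset C^{7/8}$, we have $|v|/\rho\le CP$, and (3.2) gives $|\nabla\hat\Psi|\le CP$ on $S$. The strip has width $2c_0\rho^2$, so

$$\int_S|DX|^2|\nabla\hat\Psi|^2\le C\int_0^\ell(\rho^2v_s^2+\rho^{-2}v^2)P^2\,ds\le C\int_0^\ell(v_s^4+P^4)\,ds\le CW^2.$$

The last step uses $\int\rho^{-4}\le C\tau^{-3/2}$ and $\int\rho^{-1/2}\le C$. The Cauchy–Schwarz inequality finishes the proof. ∎

The next lemma is the only form of the lubrication approximation that we need.

**Lemma 5.** *Let $\zeta\in C_c^\infty(0,\infty)$ and $\varphi(s)=\zeta(s/\lambda)$. If $\lambda$ is small and $\tau\le\lambda^2$, then for every odd $\Theta$,*

$$\Big|a_\eta(\Theta,\varphi)-\mu_1\int\frac{\Theta\varphi}{h}\,ds\Big|\le C_\zeta\|\Theta\|_a.$$

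*Proof.* We have $a_\eta(\Theta,\varphi)=\int\mu\nabla\hat\Theta\cdot\nabla f$ for every $f\in H_0^1(Q)$ with trace $\varphi$ on $\gamma_\eta$. Take $f=\varphi(x)y/h(x)$ for $y<h(x)$, and $f=\varphi(x)\chi((y-h(x))/\lambda)$ for $y>h(x)$. Then $\int_{\Omega_1}\hat\Theta_yf_y=\int\Theta\varphi/h$. The remaining derivatives, namely $f_x$ in $\Omega_1$ and $\nabla f$ in $\Omega_2$, are $O(\lambda^{-1})$ and are supported in a set of area $O(\lambda^2)$. ∎

## 4. Estimates for a slowly moving neck

Call a smooth admissible solution **$K$-slow** on a time interval if $|\tau'|\le K\tau^{1/5}$ there. Put

$$D(t)=\|\Psi_t\|_a+\|v\|_{H^2}.$$

**Proposition 6.** *For every $M_0$ there are constants $M,H$ with the following property. For every $K$ there are $d_K,C_K>0$ such that, if a solution is $K$-slow on $[0,t_1]$ and*

$$\|v(0)\|_{H^1}\le M_0,\qquad d:=\tau(0)+t_1\le d_K,$$

*then for $0\le t\le t'\le t_1$,*

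$$\sup_{[0,t_1]}\|v\|_{H^1}^2+\int_0^{t_1}D^2\le M^2,\qquad\int_0^{t_1}W^2\le C_Kd^{1/10}, \tag{4.1}$$

$$|\tau'(t')-\tau'(t)|\le H\Big(|t'-t|^{1/4}+\max_{[t,t']}\tau^{1/4}\Big), \tag{4.2}$$

$$\|\eta(t)\|_{C^{2,2/5}}\le C_K,\qquad\|\eta(t')-\eta(t)\|_{C^2}\le C_K|t'-t|^{1/6}. \tag{4.3}$$

It is essential that $H$ does not depend on $K$.

*Proof.* **Step 1: an energy inequality.** Differentiating the weak form of (2.3) in time gives

$$a(\Psi_t,\varphi)+\dot a(\Psi,\varphi)=-\int_0^\ell q_t\varphi_s\,ds=-L''(\eta)[v,\varphi_s] \tag{4.4}$$

for odd $\varphi$. By (2.2),

$$|q_t+mv_{ss}|\le C(|v|+|v_s|). \tag{4.5}$$

By (3.1) and (3.3), the left side of (4.4) is at most $C(\|\Psi_t\|_a+W)\|\varphi_s\|_{L^2}$ in absolute value. Since $\varphi_s$ is an arbitrary even function of mean zero, this bounds $q_t$ minus its mean in $L^2$. Also $|\int q_t|=|L''(\eta)[v,1]|\le C\|v\|_{H^1}$. Hence

$$\|v\|_{H^2}\le C\big(\|\Psi_t\|_a+W+\|v\|_{H^1}\big). \tag{4.6}$$

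Choose $C_0$ so that $E=L''(\eta)[v,v]+C_0\|v\|_{L^2}^2\asymp\|v\|_{H^1}^2$. Taking $\varphi=\Psi_t$ in (4.4) gives

$$\tfrac12E'+\|\Psi_t\|_a^2=-\dot a(\Psi,\Psi_t)+\tfrac12L'''(\eta)[v,v,v]-C_0\int v_s\Psi_t\,ds.$$

The right side is at most $C(W+\|v\|_{H^1})\|\Psi_t\|_a+C\|v\|_{W^{1,8}}^3$. Together with (4.6), this yields

$$E'+cD^2\le C(1+W^2). \tag{4.7}$$

**Step 2: averages of the velocity.** Fix $\beta\in C_c^\infty(0,1)$ with integral one, and set

$$B(\lambda,t)=\int_0^1v(\lambda\xi,t)\beta(\xi)\,d\xi=-\lambda^{-2}\int_0^\lambda\Psi(s,t)\beta'(s/\lambda)\,ds.$$

Since $v(0,t)=\tau'$ and $v_s(0,t)=0$, the first expression gives

$$|B-\tau'|\le C\min\{\lambda^{1/2}\|v\|_{H^1},\ \lambda^{3/2}D\},\qquad|B_\lambda|\le C\lambda^{1/2}D. \tag{4.8}$$

The second expression and (3.1) give

$$|B_t|\le C\lambda^{-2}\Big(\int_0^\lambda\rho^2\Big)^{1/2}\|\Psi_t\|_a\le C\lambda^{-1/2}D\qquad\text{if }\lambda^2\ge\tau. \tag{4.9}$$

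**Step 3: the singular term.** We will choose $M\ge M_0$ depending only on $M_0$. By continuity in time, it suffices to prove (4.1) under the extra assumption $\|v\|_{H^1}\le2M$ on $[0,t_1]$. Then $\tau\le C_Kd$, where $C_K$ may also depend on $M$. We take $d_K$ so small that $\tau\le1$ and all averaging scales below are less than $\ell$.

Put $b(t)=B(\tau(t)^{2/5},t)$ and $e=\tau'-b$. Slowness, (4.8) and (4.9) give

$$|b|\le C_K\tau^{1/5},\qquad e^4\le C_K\tau^{8/5}D^2,$$

$$|b'|\le|B_t|+\tau^{-3/5}|\tau'||B_\lambda|\le C_K\tau^{-1/5}D.$$

For the bound on $e^4$ we used each of the two bounds on $|B-\tau'|$ twice. Write

$$J_b=\int_0^{t_1}b^4\tau^{-3/2}\,dt,\qquad J_e=\int_0^{t_1}e^4\tau^{-3/2}\,dt,\qquad Y=\int_0^{t_1}D^2\,dt.$$

Then $J_e\le C_Kd^{1/10}Y$. Since $b^4=b^3\tau'-b^3e$, integration by parts gives

$$
\begin{aligned}
J_b&=\Big[-2b^3\tau^{-1/2}\Big]_0^{t_1}+6\int_0^{t_1} b^2b'\tau^{-1/2}\,dt-\int_0^{t_1} b^3e\,\tau^{-3/2}\,dt\\
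&\le C_Kd^{1/10}+C_Kd^{1/20}J_b^{1/2}Y^{1/2}+J_b^{3/4}J_e^{1/4}.
\end{aligned}
$$

By Young's inequality, $J_b\le C_Kd^{1/10}(1+Y)$. The Gagliardo–Nirenberg inequality gives $\|v\|_{W^{1,8}}^4\le C\|v\|_{H^1}^{5/2}D^{3/2}$, whose time integral is at most $C_Kt_1^{1/4}Y^{3/4}$. As $|\tau'|^4\le8(b^4+e^4)$, we obtain

$$\int_0^{t_1}W^2\,dt\le C_Kd^{1/10}(1+Y).$$

Integrate (4.7), and take $d_K$ small enough to absorb this term. The result is

$$\sup\|v\|_{H^1}^2+Y\le C_*(1+M_0^2),$$

where $C_*\ge1$ is independent of $K$ and $M$. Choosing $M^2=C_*(1+M_0^2)$ proves (4.1).

**Step 4: the remaining bounds.** Take $\lambda=|t'-t|^{1/2}+\max_{[t,t']}\tau^{1/2}$. By (4.1), (4.8) and (4.9),

$$|\tau'(t')-\tau'(t)|\le CM\big(\lambda^{1/2}+\lambda^{-1/2}|t'-t|^{1/2}\big).$$

This gives (4.2). Next, (2.3) and (3.2) with $\alpha=1/2$ give

$$|q_s|\le C\big(K\tau^{1/5}\rho^{-1}+M\rho^{-1/2}\big)\le C_Ks^{-3/5}.$$

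So $q$ is bounded in $C^{2/5}$, and by (2.2) so is $\eta_{ss}$. Interpolating with $\|\eta(t')-\eta(t)\|_{C^0}\le CM|t'-t|$ completes (4.3). ∎

**Corollary 7.** *Suppose a maximal solution is $K$-slow on $[0,T_*)$, with $\|v(0)\|_{H^1}\le M_0$ and $\tau(0)+T_*\le d_K$. Then $\eta(t)$ converges in $C^2$ and $\tau(t)\to0$ as $t\uparrow T_*$.*

*Proof.* Convergence follows from (4.3). Suppose $\lim\tau>0$, so that the domains do not degenerate. By (4.1), $\Psi$ is bounded in $C^{1,1/2}$. Hence $q_s=\mathcal A_\eta\Psi$ is bounded in $C^{1/2}$, and (2.2) bounds $\eta$ in $C^{3,1/2}$. The interface then converges in $C^3$ to an embedded interface disjoint from the walls. This contradicts (LT). ∎

## 5. A connected family of initial data

We need data close to $\gamma_*$ whose velocity is bounded in $H^1$ and is prescribed near the neck. We obtain them by choosing the flux and solving (2.3) for the shape. The first step is to balance the term $R(\eta)$ by a flux that vanishes near the neck.

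**Lemma 8.** *For every $\nu>0$ there is $s_1\in(0,s_0/2)$ with the following property. To each admissible $\eta$ with $\tau\le s_1^2$ one can assign a smooth odd function $\varphi_\eta$, vanishing on $[0,s_1]$, such that*

$$\operatorname{osc}_{[0,\ell]}\Big(\int_0^s\mathcal A_\eta\varphi_\eta-R(\eta)\Big)\le\nu.$$

*For every $i$, the map $\eta\mapsto\varphi_\eta$ is continuous from $C^2$ to $C^i$ and has bounded range.*

*Proof.* Constants in this proof may depend on $\nu$. Mollify $R(\eta)$ with a fixed even kernel, so that the uniform error is at most $\nu/4$. Let $f$ be the derivative of the result. It is odd and bounded in $C^1$. It suffices to arrange that $\|\mathcal A_\eta\varphi_\eta-f\|_{L^1}\le\nu/2$.

By (3.1) and the Lax–Milgram lemma, the equation $\mathcal A_\eta\varphi_1=f$ has a weak solution with $\|\varphi_1\|_a\le C$. The function $\psi=\hat\varphi_1$ solves a transmission problem across the $C^2$ curve $\gamma_\eta$, or a Neumann problem if $\mu_2=0$. Apply the local $W^{2,4}$ estimates for these problems, after reflection at $s=\ell$; see [PS, §2] for the transmission problem. They bound $\varphi_1$ in $C^{1,1/2}([s',\ell])$ for every fixed $s'>0$, uniformly in $\eta$.

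We now cut off logarithmically. For large $j$, let $\omega(z)=\chi(\log|z|/(2j))$ for $|z|<1$, and $\omega=1$ elsewhere. Thus $\omega=0$ for $|z|\le e^{-2j}$, $\omega=1$ for $|z|\ge e^{-j}$, and

$$\|\nabla\omega\|_{L^2}+\big\||z|\Delta\omega\big\|_{L^2}\le Cj^{-1/2}.$$

Put $s_1=e^{-2j}/4$ and assume $\tau\le s_1^2$. On the interface, wherever $\nabla\omega\ne0$,

$$|\partial_{\mathbf n}\omega|\le\frac{C|h-xh'|}{j|z|^2}\le\frac Cj.$$

Let $\varphi_2=\omega\varphi_1$, with $\omega$ evaluated on $\gamma_\eta$. By (2.1), it vanishes on $[0,2s_1]$. For smooth odd $\zeta$, integration by parts in each phase gives

$$
\begin{aligned}
a_\eta(\varphi_2,\zeta)&=\int_Q\mu\nabla(\omega\psi)\cdot\nabla\hat\zeta\\
&=\int_0^\ell\omega f\zeta\,ds-\int_Q\mu\hat\zeta\,(2\nabla\omega\cdot\nabla\psi+\psi\Delta\omega)+(\mu_1-\mu_2)\int_{\gamma_\eta}\zeta\varphi_1\partial_{\mathbf n}\omega.
\end{aligned}
$$

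The maximum principle gives $|\hat\zeta|\le\|\zeta\|_{L^\infty}$. Hardy's inequality in $y$ gives $\int_{[0,s_0]^2}\mu\psi^2/y^2\le C\|\varphi_1\|_a^2$; when $\mu_2=0$, it is applied on $0<y<h(x)$. Also $\|\varphi_1\|_{L^1}\le C$ by (3.1), and $\|(1-\omega)f\|_{L^1}\le Ce^{-j}$. By duality,

$$\|\mathcal A_\eta\varphi_2-f\|_{L^1}\le Cj^{-1/2}.$$

Fix $j$ so that this is at most $\nu/4$.

The functions $\varphi_2$ are now bounded in $C^{1,1/2}$. Let $\varphi_\eta$ be the mollification of $\varphi_2$ by an even kernel at a fixed scale less than $s_1$. If this scale is small enough, (3.2) gives

$$\|\mathcal A_\eta(\varphi_\eta-\varphi_2)\|_{L^1}\le C\|\varphi_\eta-\varphi_2\|_{C^{1,1/4}}\le\nu/4.$$

Finally, pulling back to a fixed domain shows that $a_\eta$, and hence $\varphi_1\in L^2$, depends continuously on admissible $\eta$. Because the last mollifier is fixed, $\varphi_\eta$ is continuous and bounded in every $C^i$. ∎

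Fix a smooth odd function $\Phi_0$ on $\mathbb R$ with

$$\Phi_0'(0)=-1,\qquad\Phi_0(\xi)=\xi\quad\text{for }\xi\ge1.$$

As a flux, it describes a neck that closes at its centre and opens farther out.

**Proposition 9.** *Let $0<\delta\le\delta_0$. There are $M_0,s_1>0$ such that the following holds for any $0<\sigma_0<\sigma_1$ and all sufficiently small $\varepsilon>0$. There is a set $\mathcal C_\varepsilon$ of smooth admissible functions, connected in $C^\infty$, on which $\tau$ ranges over $[\sigma_0\varepsilon^5,\sigma_1\varepsilon^5]$. Every $\eta\in\mathcal C_\varepsilon$, with the flux $\Psi$ determined by (2.3), satisfies*

$$\|\eta\|_{C^2}\le\delta/4,\qquad\|\Psi_s\|_{H^1}\le M_0,\qquad\Psi(s)=\varepsilon^3\Phi_0(s/\varepsilon^2)\quad\text{on }[0,s_1]. \tag{5.1}$$

*In particular, the corresponding solutions have $\tau'(0)=-\varepsilon$.*

*Proof.* Let $\Psi^\varepsilon(s)=\varepsilon^3\Phi_0(s/\varepsilon^2)\chi(s/s_0)$. Then

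$$\|\Psi_s^\varepsilon\|_{H^1}\le C,\qquad\|\Psi_s^\varepsilon\|_{C^{1/4}}\le C\varepsilon^{1/2}.$$

For $\tau\ge\sigma_0\varepsilon^5$, estimate (3.2) gives

$$\|\mathcal A_\eta\Psi^\varepsilon\|_{L^1}\le C\big(\varepsilon|\log(\sigma_0\varepsilon^5)|+\varepsilon^{1/2}\big)\longrightarrow0. \tag{5.2}$$

Let $X$ be the set of even $g\in C^2$ with $g(0)=0$ and $\|g\|_{C^2}\le\delta/8$. For $(\sigma,g)\in[\sigma_0,\sigma_1]\times X$, put

$$\eta=\sigma\varepsilon^5+g,\qquad\Psi_\eta=\varphi_\eta+\Psi^\varepsilon,\qquad e_\eta=\int_0^s\mathcal A_\eta\Psi_\eta-R(\eta).$$

Here $\varphi_\eta$ comes from Lemma 8, with $\nu$ to be chosen. By (5.2), $\operatorname{osc}e_\eta\le2\nu$ for small $\varepsilon$. Define $\tilde g$ by

$$-m(\eta)\tilde g_{ss}=e_\eta-c_\eta,\qquad\tilde g(0)=\tilde g_s(0)=0,\qquad c_\eta=\frac{\int_0^\ell e_\eta/m(\eta)}{\int_0^\ell1/m(\eta)}.$$

Then $\tilde g_s(\ell)=0$, so $\tilde g$ is an even $C^2$ function. Moreover $\|\tilde g\|_{C^2}\le C\nu$, with $C$ independent of $\nu$. Fix $\nu$ so that $C\nu\le\delta/8$. This fixes $s_1$, and a bound $M_0$ for $\|\partial_s\Psi_\eta\|_{H^1}$, independently of $\sigma_0,\sigma_1,\varepsilon$.

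For fixed $\varepsilon$, (3.2) bounds $\mathcal A_\eta\Psi_\eta$ in $L^\infty$. This function depends continuously on $\eta$ as a distribution, so its primitive depends continuously on $\eta$ in $C^0$. Thus $(\sigma,g)\mapsto\tilde g$ is continuous into $X$, and its range is bounded in $C^{2,1}$. By (FP), there is a compact connected set of fixed points projecting onto $[\sigma_0,\sigma_1]$. Let $\mathcal C_\varepsilon$ be the corresponding set of functions $\eta$.

At a fixed point, (2.2) gives $q(\eta)=\int_0^s\mathcal A_\eta\Psi_\eta-c_\eta$. So $\Psi_\eta$ is the flux in (2.3), and (5.1) follows.

It remains to prove smoothness. For fixed $\varepsilon$ and $i\ge2$, a bound on $\eta$ in $C^{i,1/2}$ gives a bound on $\mathcal A_\eta\Psi_\eta$ in $C^{i-1,1/2}$ by Schauder estimates. The fixed point equation then bounds $\eta$ in $C^{i+1,1/2}$. Hence $\mathcal C_\varepsilon$ is bounded in every $C^i$, and the $C^2$ and $C^\infty$ topologies agree on it. ∎

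## 6. A slow neck that survives must reopen

Fix $\delta\in(0,\delta_0]$. This fixes $M_0$, and with it $M$ and $H$. We consider solutions with data in $\mathcal C_\varepsilon$ up to the time

$$T=\theta_1\varepsilon^4,$$

where $\theta_1\ge1$ is chosen below. Throughout, $\varepsilon$ is taken small after $\theta_1,\sigma_0,\sigma_1,K$ have been fixed.

Suppose such a solution is $K$-slow on $[0,t_1]\subset[0,T]$. Then Proposition 6 applies. By (4.1), $\max\tau\to0$ as $\varepsilon\to0$, uniformly over these solutions. Slowness gives $\max|\tau'|\to0$, and therefore $\max\tau=o(\varepsilon^4)$. Now (4.2), (4.3) and (5.1) give, for small $\varepsilon$,

$$|\tau'|\le\Lambda\varepsilon,\qquad\|\eta\|_{C^2}\le\delta/2\qquad\text{on }[0,t_1],\qquad\text{where }\Lambda:=2+H\theta_1^{1/4}. \tag{6.1}$$

**Proposition 10.** *There is $\theta_1\ge1$, independent of $\sigma_0,\sigma_1,K$, such that for all sufficiently small $\varepsilon$, every solution with data in $\mathcal C_\varepsilon$ that is $K$-slow on $[0,T]$ satisfies $\tau(T)\ge\tau(0)$.*

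*Proof.* Fix $\theta_1$, and suppose there are counterexamples along a sequence $\varepsilon\to0$. We show that $\theta_1$ is then bounded by a constant depending only on $k,\mu_1,\Phi_0$.

**Step 1: compactness.** Set $\Phi^\varepsilon(\xi,\theta)=\varepsilon^{-3}\Psi(\varepsilon^2\xi,\varepsilon^4\theta)$. By (3.1) and (4.1),

$$\sup_\theta\int|\Phi^\varepsilon_{\xi\xi}|^2\,d\xi+\iint\Big(|\Phi^\varepsilon_{\xi\xi\xi}|^2+\frac{|\Phi^\varepsilon_\theta|^2}{\xi^2+\varepsilon^{-4}\tau}\Big)\,d\xi\,d\theta\le CM^2.$$

The integrals run over $0<\xi<\ell\varepsilon^{-2}$ and $0<\theta<\theta_1$. At $\xi=0$ we have $\Phi^\varepsilon=\Phi^\varepsilon_{\xi\xi}=0$ and $|\Phi^\varepsilon_\xi|\le\Lambda$.

By Arzelà–Ascoli and interpolation, a subsequence converges in $C([0,\theta_1];C^1_{\rm loc}[0,\infty))$ to a function $\Phi$ with $\Phi(\cdot,0)=\Phi_0$. Put $\Theta=\Phi-\xi$. Its initial value is smooth, compactly supported, and zero at $\xi=0$. By weak lower semicontinuity,

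$$\Theta/\xi\in H^1\big(0,\theta_1;L^2(0,\infty)\big),\qquad\Theta_{\xi\xi}\in L^2\big(0,\theta_1;H_0^1(0,\infty)\big). \tag{6.2}$$

**Step 2: the limit equation.** Pass to a subsequence along which $h_{ss}(0,0)/2\to k_1\in[k/4,k]$. By (4.3) and $\tau=o(\varepsilon^4)$, we have

$$\varepsilon^{-4}h(\varepsilon^2\xi,\varepsilon^4\theta)\to k_1\xi^2,\qquad m=(1+h_s^2)^{-3/2}\to1,$$

locally uniformly in $(\xi,\theta)$.

For $\zeta\in C_c^\infty(0,\infty)$, insert $\varphi=\zeta(s/\varepsilon^2)$ in (4.4) and multiply by $\varepsilon^3$. We have $\|\varphi\|_a+\|\varphi_s\|_{L^2}\le C_\zeta\varepsilon^{-1}$. Lemmas 4 and 5 and (4.5) therefore give

$$\Big|\mu_1\int\frac{\Phi^\varepsilon_\theta\,\zeta}{\varepsilon^{-4}h}\,d\xi-\int m\,\Phi^\varepsilon_{\xi\xi\xi}\zeta'\,d\xi\Big|\le C_\zeta\big(\varepsilon^3D+\varepsilon^2W+\varepsilon^2M\big).$$

Since $d\theta=\varepsilon^{-4}dt$, the right side tends to zero in $L^2(0,\theta_1)$ by (4.1). Thus, for almost every $\theta$,

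$$\frac{\mu_1}{k_1}\int_0^\infty\frac{\Theta_\theta\,\zeta}{\xi^2}\,d\xi=\int_0^\infty\Theta_{\xi\xi\xi}\,\zeta'\,d\xi. \tag{6.3}$$

By (6.2) and Hardy's inequality, this extends to all $\zeta\in H_0^1(0,\infty)$.

**Step 3: decay.** Take $\zeta=\chi(\xi/\lambda)\Theta$ in (6.3). Since $\Theta_{\xi\xi}(0,\theta)=0$, the right side equals $-\int\Theta_{\xi\xi}\zeta''$. On $I=(\lambda/2,\lambda)$, interpolation gives

$$\lambda^{-2}\|\Theta\|_{L^2(I)}+\lambda^{-1}\|\Theta_\xi\|_{L^2(I)}\le C\big(\lambda^{-1}\|\Theta/\xi\|_{L^2(I)}+\|\Theta_{\xi\xi}\|_{L^2(I)}\big).$$

So the terms containing derivatives of the cutoff vanish as $\lambda\to\infty$, and

$$\frac{\mu_1}{2k_1}\frac d{d\theta}\|\Theta/\xi\|_{L^2}^2+\|\Theta_{\xi\xi}\|_{L^2}^2=0.$$

Hence $\sup_\theta\|\Theta/\xi\|_{L^2}^2+\int_0^{\theta_1}\|\Theta_{\xi\xi}\|_{L^2}^2\,d\theta$ is bounded in terms of $k,\mu_1,\Phi_0$ only.

Taylor's formula gives $|\Theta_\xi(0,\theta)-\Theta(\xi,\theta)/\xi|\le\xi^{1/2}\|\Theta_{\xi\xi}\|_{L^2}$. Averaging over $0<\xi<\lambda$, we find

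$$|\Theta_\xi(0,\theta)|\le\lambda^{-1/2}\|\Theta/\xi\|_{L^2}+\lambda^{1/2}\|\Theta_{\xi\xi}\|_{L^2}.$$

With $\lambda=\theta_1^{1/2}$, this gives $\int_0^{\theta_1}|\Theta_\xi(0,\theta)|\,d\theta\le C_1\theta_1^{3/4}$, where $C_1=C_1(k,\mu_1,\Phi_0)$. Consequently

$$\frac{\tau(T)-\tau(0)}{\varepsilon^5}=\int_0^{\theta_1}\Phi_\xi^\varepsilon(0,\theta)\,d\theta\ \longrightarrow\ \theta_1+\int_0^{\theta_1}\Theta_\xi(0,\theta)\,d\theta\ \ge\ \theta_1-C_1\theta_1^{3/4}.$$

The left side is negative by assumption, so $\theta_1\le C_1^4$. The proposition therefore holds with $\theta_1=1+C_1^4$. ∎

## 7. Proof of Theorem 1

With $\delta,H,\theta_1,\Lambda$ fixed as above, choose $K_0\ge2$ so that

$$H\big((2K_0^{-5})^{1/4}+K_0^{-1}\big)<\tfrac12. \tag{7.1}$$

Set

$$\sigma_0=K_0^{-5},\qquad\sigma_1=\Lambda^5+\Lambda\theta_1,\qquad K=2\Lambda K_0.$$

Finally, take $\varepsilon$ so small that the results of Sections 4–6 apply, $T<\delta$, and $\tau\le1$ for all $K$-slow solutions under consideration.

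Call an element of $\mathcal C_\varepsilon$ **good** if its solution has $T_*>T$ and is given on $[0,T]$ by an admissible $\eta$ with

$$\|\eta\|_{C^2}<\delta,\qquad|\tau'|<K\tau^{1/5}. \tag{7.2}$$

By (LT), the set $\mathcal G$ of good data is open in $\mathcal C_\varepsilon$.

**Step 1: data with $\tau(0)=\sigma_1\varepsilon^5$ are good.** The inequalities (7.2) hold at $t=0$. As long as they hold and $t\le T$, (6.1) gives

$$\|\eta\|_{C^2}\le\delta/2,\qquad\tau\ge\Lambda^5\varepsilon^5,\qquad|\tau'|\le\Lambda\varepsilon\le\tau^{1/5}.$$

By continuity they persist on $[0,T]\cap[0,T_*)$. Corollary 7 then excludes $T_*\le T$.

**Step 2: a fast neck cannot turn around.** Consider a good solution and a time $t_0\in[0,T]$ at which

$$p:=|\tau'(t_0)|\ge K_0\tau(t_0)^{1/5}.$$

Move from $t_0$ in the time direction in which $\tau$ decreases. We claim that $\tau$ keeps decreasing until an endpoint of $[0,T]$ is reached, and that this endpoint is within $\Delta=2\tau(t_0)/p$ of $t_0$.

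Indeed, $\Delta\le2K_0^{-5}p^4$ and $\tau(t_0)^{1/4}\le p/K_0$. As long as $\tau$ has been decreasing and $|t-t_0|\le\Delta$, estimates (4.2) and (7.1) give

$$|\tau'(t)-\tau'(t_0)|\le H\big(\Delta^{1/4}+\tau(t_0)^{1/4}\big)<p/2.$$

So $\tau$ continues to decrease, at a rate greater than $p/2$. Since $\tau$ stays positive, this cannot last for a time $\Delta$. The claim follows.

**Step 3: data with $\tau(0)=\sigma_0\varepsilon^5$ are not good.** For these data, $\tau'(0)=-\varepsilon=-K_0\tau(0)^{1/5}$. If they were good, Step 2 would give $T\le2\sigma_0\varepsilon^4<\varepsilon^4$. This contradicts $\theta_1\ge1$.

**Step 4: good solutions satisfy better bounds.** We claim that on $[0,T]$,

$$\|\eta\|_{C^2}\le\delta/2,\qquad|\tau'|\le\tfrac K2\tau^{1/5}. \tag{7.3}$$

The first bound is in (6.1). The second is clear at times where $|\tau'|<K_0\tau^{1/5}$. At any other time $t_0$, Step 2 and Proposition 10 give

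$$\tau(t_0)\ge\min\{\tau(0),\tau(T)\}=\tau(0)\ge\sigma_0\varepsilon^5.$$

Then (6.1) gives $|\tau'(t_0)|\le\Lambda\varepsilon\le\Lambda K_0\tau(t_0)^{1/5}$, as claimed.

**Step 5: the threshold solution.** The set $\mathcal G$ is a nonempty, proper, open subset of the connected set $\mathcal C_\varepsilon$. So there is a datum in $\mathcal C_\varepsilon\setminus\mathcal G$ that is a limit of good data. By (LT), its solution satisfies (7.3) on $[0,T]\cap[0,T_*)$. If $T_*>T$, this datum would be good. Hence $T_*\le T<\delta$.

By Corollary 7, $\eta(t)$ converges in $C^2$ and $\tau(t)\to0$ as $t\uparrow T_*$. By (4.3), $\eta$ stays bounded in $C^{2,2/5}$. Integrating $|(\tau^{4/5})'|\le K$ gives

$$\tau(t)\le\big(K(T_*-t)\big)^{5/4}.$$

Finally, $\|\gamma_\eta-\gamma_*\|_{C^2}\le C\delta$. Since $\delta$ was arbitrary, Theorem 1 follows. ∎

## 8. Proof of Theorem 2

Take $\ell=\pi$ and $h=h_*+\eta$, so that $h\asymp\rho^2$ on $[0,\pi]$ for admissible $\eta$. For even solutions, (1.2) is exactly (2.3) with

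$$a_\eta(\varphi,\zeta)=\int_0^\pi\frac{\varphi\zeta}h\,ds,\qquad\mathcal A_\eta\varphi=\frac\varphi h,\qquad L=\frac12\int_0^\pi h_s^2\,ds,\qquad m=1,\qquad R=-h_*''.$$

The equation is uniformly parabolic while $h$ is bounded below, and the analogue of (LT) is classical; see [BF]. Apart from regularity at fixed positive $\tau$, which is evident here, Sections 4–7 use the form $a_\eta$ only through Lemmas 3, 4, 5 and 8. We check their analogues.

- Estimate (3.1) follows from $h\asymp\rho^2$ and Hardy's inequality. The bound on $\mathcal A_\eta\varphi$ in (3.2) follows from $|\varphi|\le|\varphi_s(0)|s+\|\varphi_s\|_{C^\alpha}s^{1+\alpha}$.
- We have $\dot a(\Psi,\varphi)=-\int v\Psi\varphi/h^2$. With $P$ as in Lemma 4, $|v|/\sqrt h+|\Psi|/h\le CP$. Hence $|\dot a(\Psi,\varphi)|\le C\|P\|_{L^4}^2\|\varphi\|_a$, which gives (3.3).
- Lemma 5 holds with $\mu_1=1$ and no error.
- In Lemma 8, take $\varphi_2=(1-\chi(s/(4s_1)))hf$. Then $\|\mathcal A_\eta\varphi_2-f\|_{L^1}\le Cs_1$. Choose $s_1$ small and mollify as before.

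The proof in Sections 4–7 therefore applies and gives Theorem 2. ∎

## References

[A] R. Almgren, *Singularity formation in Hele-Shaw bubbles*, Phys. Fluids 8 (1996), 344–352.

[ABB] R. Almgren, A. Bertozzi, M. Brenner, *Stable and unstable singularities in the unforced Hele-Shaw cell*, Phys. Fluids 8 (1996), 1356–1370.

[An] S. Angenent, *Nonlinear analytic semiflows*, Proc. Roy. Soc. Edinburgh A 115 (1990), 91–107.

[BBD] E. Beretta, M. Bertsch, R. Dal Passo, *Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation*, Arch. Rational Mech. Anal. 129 (1995), 175–200.

[BBDK] A. Bertozzi, M. Brenner, T. Dupont, L. Kadanoff, *Singularities and similarities in interface flows*, in Trends and Perspectives in Applied Mathematics, Springer, 1994, 155–208.

[BF] F. Bernis, A. Friedman, *Higher order nonlinear degenerate parabolic equations*, J. Differential Equations 83 (1990), 179–206.

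[Br] F. Browder, *On continuity of fixed points under deformations of continuous mappings*, Summa Brasil. Math. 4 (1960), 183–191.

[C+] P. Constantin, T. Dupont, R. Goldstein, L. Kadanoff, M. Shelley, S.-M. Zhou, *Droplet breakup in a model of the Hele-Shaw cell*, Phys. Rev. E 47 (1993), 4169–4181.

[CCFG] A. Castro, D. Córdoba, C. Fefferman, F. Gancedo, *Splash singularities for the one-phase Muskat problem in stable regimes*, arXiv:1311.7653.

[CENV] P. Constantin, T. Elgindi, H. Nguyen, V. Vicol, *On singularity formation in a Hele-Shaw model*, Comm. Math. Phys. 363 (2018), 139–171.

[D+] R. Dharma, M. Dallaston, M. Fontelos, B. Bradshaw-Hajek, S. McCue, *Self-similar rupture of a thin viscous filament in a Hele-Shaw cell*, arXiv:2611.25298.

[DGKZ] T. Dupont, R. Goldstein, L. Kadanoff, S.-M. Zhou, *Finite-time singularity formation in Hele-Shaw systems*, Phys. Rev. E 47 (1993), 4182–4196.

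[EMW] J. Escher, B.-V. Matioc, C. Walker, *The domain of parabolicity for the Muskat problem*, arXiv:1507.02601.

[ES] J. Escher, G. Simonett, *Classical solutions for Hele-Shaw models with surface tension*, Adv. Differential Equations 2 (1997), 619–642.

[Gl] G. Glaeser, *Racine carrée d'une fonction différentiable*, Ann. Inst. Fourier 13 (1963), 203–210.

[GPS] R. Goldstein, A. Pesci, M. Shelley, *Topology transitions and singularities in viscous flows*, Phys. Rev. Lett. 70 (1993), 3043–3046.

[GS] F. Gancedo, R. Strain, *Absence of splash singularities for SQG sharp fronts and the Muskat problem*, arXiv:1309.4023.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[KB] J. King, M. Bowen, *Touchdown-singularity formation and criticality in the thin-film equation*, Phil. Trans. Roy. Soc. A 383 (2025), 20230375.

[N] H. Q. Nguyen, *On well-posedness of the Muskat problem with surface tension*, Adv. Math. 374 (2020), 107344.

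[PS] J. Prüss, G. Simonett, *On the Muskat flow*, arXiv:1606.03683.

[R] *Finite-time rupture for the thin-film equation for $0<n<1$*, preprint, arXiv:2612.11577.
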